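\documentclass[letterpaper,12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\def\Br{{\rm Br}}
\def\CH{{\rm CH}}
\def\Gal{{\rm Gal}}
\def\sw{{\rm sw}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\O{{\cal O}}
\def\ov{\overline}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}

\title{$R$-equivalence on rational surfaces over dyadic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over every finite extension of $\Q_2$ we construct a del Pezzo surface of degree two with $\CH_0=\Z$ on which $R$-equivalence is non-trivial. We also construct conic bundles with $\CH_0=\Z$ and arbitrarily many $R$-equivalence classes. The obstruction comes from a comparison of Swan conductors.
\end{abstract}

\section{Introduction}

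Manin introduced $R$-equivalence in his work on cubic surfaces \cite{Man}, and it has since become a basic way of organising the rational points of a variety. Let $X$ be a smooth projective variety over a field $k$. Then $R$-equivalence is the equivalence relation on $X(k)$ generated by the pairs $(\gamma(0),\gamma(\infty))$, where $\gamma:\P^1_k\to X$ is a morphism. Points that are $R$-equivalent are rationally equivalent, and every element of $\Br(X)$ takes the same value at rationally equivalent points. So there are maps
$$
X(k)/R\longrightarrow \CH_0(X)\longrightarrow {\rm Hom}(\Br(X),\Br(k)).
$$

Suppose that $X$ is a geometrically rational surface. The descent theory of Colliot-Th\'el\`ene and Sansuc raises the question whether the first map is injective. They showed that it is, provided that the universal torsors over $X$ which have a $k$-point are stably rational \cite[Prop. 2.8.12]{CTS87}. This hypothesis holds for Ch\^atelet surfaces \cite{CTSSD}, for relatively minimal conic bundles with four singular geometric fibres \cite{CTSk}, and for del Pezzo surfaces of degree four \cite{TZ}. Recently Scavia, Tschinkel and Zhang showed that injectivity can fail over function fields such as $\Q(s,t)$ and $\Q_p(t)$ with $p$ odd \cite{STZ}.

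The question is of particular interest over a $p$-adic field. There $X(k)/R$ is finite by a theorem of Koll\'ar \cite{Kol}, and injectivity would give a way to compute it. The prime $2$ has played a special role since Manin's first examples; see \cite{KSH} for the history. In this note we show that the answer is negative over every $2$-adic field, even when the Chow group is as small as possible.

\medskip
{\bf Theorem A}

{\it Let $K$ be a finite extension of $\Q_2$. There is a del Pezzo surface $X/K$ of degree $2$ such that $\deg:\CH_0(X)\to\Z$ is an isomorphism and $X(K)/R$ has at least two elements.}
\medskip

In particular every element of $\Br(X)$ has constant evaluation map on $X(K)$. The surface is a conic bundle with six singular geometric fibres. If we allow more singular fibres, the number of classes is unbounded.

\medskip
{\bf Theorem B}

{\it Let $K$ be a finite extension of $\Q_2$ and let $n\geq 1$. There is a conic bundle $X\to\P^1_K$ with $6n$ singular geometric fibres such that $\deg:\CH_0(X)\to\Z$ is an isomorphism and $X(K)/R$ has at least $n+1$ elements.}
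\medskip

The construction is explicit, and in the simplest case we determine all the classes.

\medskip
{\bf Proposition C}

{\it Let $X$ be the conic bundle over $\Q_2$ given by
$$
x_0^2-(z^2+2)\,x_1^2+\big((z^2+50)^2+2^{16}\big)\,x_2^2=0 .
$$
Then $\CH_0(X)\cong\Z$, and $X(\Q_2)$ consists of exactly two $R$-equivalence classes. They are given by $|z|<1$ and by $|z|>1$.}
\medskip

Let us describe the obstruction. A rational curve on a conic bundle gives a rational function $\varphi$ which splits the Brauer class of the generic fibre. We place two singular fibres in a small disc $D$ around $\sqrt{\pi}$, where $\pi$ is a uniformiser. If the values of $\varphi$ at rational points lie on both sides of the circle $|z|=|\sqrt\pi|$, then some Galois orbit of components of $\varphi^{-1}(D)$ carries an odd numerical invariant. The first singular fibre forces a ramified quadratic extension into the residue field of one point of such a component. The extension $K(\sqrt\pi)/K$ has the largest possible Swan conductor, and we deduce from this that the ramified extension lies in the field of definition of the whole component. The second singular fibre then contradicts the parity.

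Section 2 contains notation and the standard facts that we need. The obstruction is established in section 3. We apply it to conic bundles in section 4 and to del Pezzo surfaces in section 5.

{\it Relation to other work}. The closest earlier result is that of \cite{STZ}. As there, we study $R$-equivalence through the rational functions that split a quaternion algebra over $K(z)$; see also \cite{Bou} for this point of view. The obstruction of \cite[Prop. 3.1]{STZ} needs a valuation of residue characteristic different from $2$ whose value group $\Gamma$ satisfies $\dim\Gamma/2\Gamma\geq 2$, so it does not apply to local fields. Ours uses wild ramification instead. Lemma \ref{cond} is a case of Herbrand's theorem for extensions that need not be Galois, cf. \cite[Appendice]{Del}, and we include a direct proof. The computation of $\CH_0$ through reduced norms follows the method of Bloch \cite{Bl} and of Colliot-Th\'el\`ene and Sansuc \cite{CTS81}.

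\section{Preliminaries}

The following notation is fixed throughout.

\begin{itemize}
\item $K$ is a finite extension of $\Q_2$, $\ov K$ is an algebraic closure and $C$ is the completion of $\ov K$. The valuation $v$ on $C$ is normalised by $v(K^*)=\Z$, and $|\cdot|$ is a corresponding absolute value. We put $e=v(2)$.

\item For a finite extension $F/K$ we write $G_F=\Gal(\ov K/F)$, and $v_F$ is the multiple of $v$ with $v_F(F^*)=\Z$. Residue degrees are denoted by $f(F'/F)$.

\item $I_w\subset I\subset G_K$ are the wild inertia group and the inertia group. Every finite quotient of $I/I_w$ has odd order.

\item $u\in\O_K^*$ is a unit such that $K(\sqrt u)/K$ is the unramified quadratic extension. Thus $u$ is a square in $F$ if and only if $f(F/K)$ is even.

\item $(g,h)$ is the class of a quaternion algebra. For $\alpha\in\Br(K(z))[2]$ and $b\in\ov K$, the residue of $\alpha$ at the closed point defined by $b$ is $\partial_b\alpha\in K(b)^*/K(b)^{*2}$.

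\item A conic bundle is a smooth projective surface $X$ with a morphism $\rho:X\to\P^1_K$ whose fibres are reduced plane conics. Its class is the element of $\Br(K(z))[2]$ attached to the generic fibre.
\end{itemize}

We often use that $1+x$ is a square in $F$ when $x\in F$ and $|x|<|4|$.

Let $L/K$ be a ramified quadratic extension, and let $\delta(L)$ be the valuation $v$ of its different. The Swan conductor of its character is $\sw(L)=2\delta(L)-1$. If $\varpi$ is a uniformiser of $L$ with minimal polynomial $T^2+pT+q$, then $\delta(L)=v(2\varpi+p)=\min(v(2\varpi),v(p))$. Hence
\begin{equation}\label{max}
\sw(L)\leq 2e,\quad\text{with equality if $L=K(\sqrt a)$ and $v(a)$ is odd.}
\end{equation}

Let $\varphi\in K(t)$ be non-constant, and let $m_y$ denote its multiplicity at a point $y$. If $y\in\ov K$ and $\varphi(y)=b\in\ov K$, then
\begin{equation}\label{res}
\partial_y(\varphi^*\alpha)=(\partial_b\alpha)^{m_y}\quad\text{in } K(y)^*/K(y)^{*2}.
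\end{equation}
For every $i\geq 1$, a class in $H^i(K(z),\Z/2)$ with trivial residues at all closed points of ${\mathbb A}^1_K$ comes from $H^i(K,\Z/2)$, see \cite[\S 6.9]{GS}. We also recall that $H^3(K,\Z/2)=0$ and that the corestriction $\Br(F)\to\Br(K)$ is injective for $F/K$ finite.

Finally we need three standard properties of the Berkovich projective line over $C$, see \cite[\S 4.2]{Ber} and \cite{BR}. We write $\xi(y,r)$ for the point attached to the closed disc with centre $y\in C$ and radius $r$.

\begin{itemize}
\item The group $G_K$ acts on the line, with $\tau\xi(y,r)=\xi(\tau y,r)$. This action commutes with every $\varphi\in K(t)$.

\item If $D$ is a closed disc with radius in $|C^*|$ and $\varphi$ is non-constant, then $\varphi^{-1}(D)$ is a finite disjoint union of connected affinoids. We call them its components. Each of them is finite and flat over $D$.

\item A connected affinoid containing two distinct points $y,y'\in C$ contains the unique arc between them, and hence the point $\xi(y,|y-y'|)$.
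\end{itemize}

\section{The main result}

We begin with two lemmas. The first says that the conjugates of an element of odd valuation which lie closest to it are the ones that detect the larger conductor.

\begin{lem}\label{cond}
Let $M/K$ be a finite extension containing ramified quadratic extensions $L$ and $L_0$ of $K$ with $\sw(L)\leq\sw(L_0)$. Let $y\in M^*$ with $v_M(y)$ odd, and let $\sigma\in I_w$ act non-trivially on $L$. Then there is $\tau\in I$ which acts non-trivially on $L_0$ and satisfies
$$
|\tau y-y|\leq|\sigma y-y| .
$$
\end{lem}

\begin{proof}
An unramified base change does not affect $I$, $I_w$ or the differents. So we may assume that $M/K$ is totally ramified. Let $\Pi$ be a uniformiser of $M$, so that $\O_M=\O_K[\Pi]$. The group $I$ acts transitively on the set $\Sigma$ of $K$-embeddings $M\to\ov K$. For $\tau\in\Sigma$ put $i(\tau)=v(\tau\Pi-\Pi)$, with $i({\rm id})=\infty$. Consider the function
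$$
\Phi(r)=\sum_{\tau\in\Sigma}\min(r,i(\tau)).
$$
It is strictly increasing, because the identity contributes $r$.

Let $\Sigma^+$ be the set of embeddings that fix $L$, and let $\Sigma^-$ be its complement. The differents of $M/K$ and $M/L$ have valuations $\sum i(\tau)$, the sums being over the elements $\tau\neq{\rm id}$ of $\Sigma$ and of $\Sigma^+$ respectively. By transitivity of the different,
$$
\delta(L)=\sum_{\tau\in\Sigma^-}i(\tau).
$$
Let $r(L)$ be the maximum of $i$ on $\Sigma^-$, and let $\lambda\in I$ induce an embedding at which it is attained. The map $\tau\mapsto\lambda^{-1}\tau$ is a bijection $\Sigma^+\to\Sigma^-$. For $\tau\in\Sigma^+$ we have
$$
i(\lambda^{-1}\tau)=v(\tau\Pi-\lambda\Pi)=\min(r(L),i(\tau)).
$$
This is the ultrametric inequality when $i(\tau)<r(L)$. Otherwise the middle term is at least $r(L)$, and it is at most $r(L)$ by maximality. Summing over $\Sigma^+$ and $\Sigma^-$ gives $\Phi(r(L))=2\delta(L)$. In the same way $\Phi(r(L_0))=2\delta(L_0)$. Therefore $r(L)\leq r(L_0)$.

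Hence there is $\tau\in I$, non-trivial on $L_0$, with $i(\tau)\geq i(\sigma)$. Moreover $i(\sigma)>v(\Pi)$ since $\sigma\in I_w$. Write $y=\Pi^m\epsilon$ with $m$ odd and $\epsilon\in\O_M^*$. Let $\mu\in\{\sigma,\tau\}$. Then $v(\mu\epsilon/\epsilon-1)\geq i(\mu)$. On the other hand $\mu\Pi/\Pi$ is a principal unit and $m$ is odd, so
$$
v\big((\mu\Pi/\Pi)^m-1\big)=v(\mu\Pi/\Pi-1)=i(\mu)-v(\Pi).
$$
It follows that $v(\mu y/y-1)=i(\mu)-v(\Pi)$, and the lemma follows.
\end{proof}

Let $\varphi\in K(t)$ be non-constant. Let $D$ be a closed disc with radius in $|C^*|$ which contains neither $\varphi(0)$ nor $\varphi(\infty)$. For a union $W$ of components of $\varphi^{-1}(D)$ and $b\in D\cap\ov K$, put
$$
n(W)=\sum_{y\in W,\ \varphi(y)=b}m_y\,v(y).
$$
For $F/K$ finite, let $n_F(W)$ be the same sum formed with $v_F$.

\begin{lem}\label{odd}
The number $n(W)$ does not depend on $b$. Suppose that $b\in D\cap F$ and that $W$ is stable under $G_F$. Then $n_F(W)$ is an integer. If it is odd, there is $y\in W$ with $\varphi(y)=b$ such that
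$$
m_y,\qquad f(F(y)/F),\qquad v_{F(y)}(y)
$$
are all odd.
\end{lem}

\begin{proof}
The coordinate $t$ is an invertible function on $W$. Its norm along $W\to D$ is therefore an invertible function on the disc $D$, and so has constant absolute value. Its value at $b$ is $\prod y^{m_y}$. This proves the first claim.

The $G_F$-orbit of a point $y$ contributes
$$
m_y\,v_F(N_{F(y)/F}\,y)=m_y\,f(F(y)/F)\,v_{F(y)}(y)
$$
to $n_F(W)$. The other claims follow.
\end{proof}

We now come to the obstruction itself.

\begin{theo}\label{wall}
Let $a,d\in K^*$. Assume that $v(a)$ is odd and that $K_1=K(\sqrt a,\sqrt d)$ is totally ramified of degree $4$ over $K$. Let $b_0$ be a square root of $a$, and let $b_1$ be a generator of $K_1/K$ with $|b_1-b_0|<|2b_0|$. Let $\alpha\in\Br(K(z))[2]$ satisfy
$$
\partial_{b_0}\alpha=d,\qquad \partial_{b_1}\alpha=u .
$$
If $\varphi\in K(t)$ is non-constant and $\varphi^*\alpha=0$, then $\varphi(\P^1(K))$ is contained in $\{|z|<|b_0|\}$ or in $\{|z|>|b_0|\}$.
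\end{theo}

\begin{proof}
No element of $K$ has absolute value $|b_0|$. So if the conclusion fails, we may change the coordinate $t$ and assume that
$$
|\varphi(0)|<|b_0|<|\varphi(\infty)| .
$$
Put $K_0=K(b_0)$, and let $D$ be the closed disc with centre $b_0$ and radius $|b_1-b_0|$. It is stable under $G_{K_0}$, it contains neither $\varphi(0)$ nor $\varphi(\infty)$, and it is disjoint from $-D$. The group $G_{K_0}$ permutes the components of $\varphi^{-1}(D)$ and preserves $n$.

{\it Step 1: an odd orbit.} Write $\varphi=g/h$ with coprime $g,h\in K[t]$, and let $\ell=\deg\varphi$. Denote the coefficients of $g$ and $h$ by $g_i$ and $h_i$. The product of the roots of $g-b_0h$ is
$$
\pm\frac{g_0-b_0h_0}{g_\ell-b_0h_\ell}.
$$
By our assumption it has the same valuation as $b_0h_0/g_\ell$. Since $h_0/g_\ell\in K^*$, the integer $n_{K_0}(\varphi^{-1}(D))$ is odd. Hence there is a $G_{K_0}$-orbit of components whose union $W$ has $n_{K_0}(W)$ odd.

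By Lemma \ref{odd} there is $y\in W$ with $\varphi(y)=b_0$ such that $m_y$, $f(M/K_0)$ and $v_M(y)$ are odd, where $M=K_0(y)=K(y)$. As $\varphi^*\alpha=0$ and $m_y$ is odd, (\ref{res}) shows that $\sqrt d\in M$.

{\it Step 2: the field of definition of a component.} Let $U$ be the component containing $y$, and let $H\subset G_{K_0}$ be its stabiliser. We claim that $H$ fixes $\sqrt d$.

Suppose first that some $\sigma\in H\cap I_w$ does not fix $\sqrt d$. Then $\sigma y\neq y$. Both points lie in $U$, so $U$ contains $\xi=\xi(y,|\sigma y-y|)$. By (\ref{max}) we can apply Lemma \ref{cond} with $L=K(\sqrt d)$ and $L_0=K_0$. We obtain $\tau\in I$ with $\tau b_0=-b_0$ and $|\tau y-y|\leq|\sigma y-y|$. This inequality means that $\tau\xi=\xi$. Thus $\tau$ fixes the point $\varphi(\xi)$ of $D$. This is impossible, because $\tau D=-D$ is disjoint from $D$.

So $H\cap I_w$ fixes $\sqrt d$. The finite quotients of $(H\cap I)/(H\cap I_w)$ have odd order, and hence $H\cap I$ fixes $\sqrt d$ too. Let $F$ be the fixed field of $H$. We have shown that $F(\sqrt d)/F$ is unramified. Now $G_M\subset H$, so $F(\sqrt d)\subset M$. Since $f(M/K)$ is odd, we get $\sqrt d\in F$. This proves the claim.

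{\it Step 3: the second singular point.} By Step 2 we have $H\subset G_{K_1}$. Therefore the components in $W$ form two $G_{K_1}$-orbits, and these are exchanged by $\Gal(K_1/K_0)$. If $W_1$ is the union of one of them, then $n(W_1)=n(W)/2$. The extension $K_1/K_0$ is ramified, so
$$
n_{K_1}(W_1)=n_{K_0}(W)
$$
is odd. Apply Lemma \ref{odd} to $W_1$ and to the point $b_1\in D\cap K_1$. We find $y'$ with $\varphi(y')=b_1$ such that $m_{y'}$ and $f(K(y')/K_1)$ are odd. Then $f(K(y')/K)$ is odd, so $u$ is not a square in $K(y')$. By (\ref{res}) the class $\varphi^*\alpha$ is ramified at $y'$, a contradiction.
\end{proof}

\begin{cor}\label{Rinv}
Let $\rho:X\to\P^1_K$ be a conic bundle whose class satisfies the assumptions of Theorem \ref{wall}. Then $\{x\in X(K):|\rho(x)|<|b_0|\}$ is a union of $R$-equivalence classes.
\end{cor}

\begin{proof}
Let $\gamma:\P^1_K\to X$ be a morphism and put $\varphi=\rho\circ\gamma$. If $\varphi$ is non-constant, then $\gamma$ is a $K(t)$-point of the pull-back of the generic conic. Hence $\varphi$ splits the class of $X$, and Theorem \ref{wall} applies.
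\end{proof}

\section{Applications to conic bundles}

We now construct classes to which Theorem \ref{wall} applies, but which zero-cycles cannot detect. Fix $n\geq 1$ and make the following choices.

\begin{itemize}
\item $d\in\O_K^*$ is a unit such that $K(\sqrt d)/K$ is ramified. It exists because $\O_K^*/\O_K^{*2}$ has order at least $4$.

\item $\pi$ is a uniformiser of $K$ such that $-\pi$ is a norm from $K(\sqrt d)$. Thus $(d,-\pi)=0$.

\item $N=2e+1$, and $\pi_j=\pi^{1+2jN}$ for $0\leq j<n$.

\item $c\in uK^{*2}$ and $\eta\in K^*$ satisfy $|c|<|4\pi_{n-1}|$ and $|\eta|<|8c|$. We put $c_j=(-1)^jc$.
\end{itemize}

Define
$$
A_j=z^2-\pi_j,\qquad B_j=(A_j-c_j)^2-d\eta^2,\qquad A=\prod_jA_j,\qquad B=\prod_jB_j,
$$
and
$$
\alpha=(A,\,dB),\qquad \beta_j=(d,A_j),\qquad\gamma_j=(u,B_j).
$$
Put $K_0=K(\sqrt\pi)$ and $K_1=K(\sqrt\pi,\sqrt d)$. The three quadratic subextensions of $K_1/K$ are ramified, so $K_1/K$ is totally ramified of degree $4$.

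The annuli
$$
{\cal R}_j=\{z:\ |4\pi_j|\leq|z|^2\leq|\pi_j/4|\}
$$
are pairwise disjoint, because $|\pi_{j+1}/\pi_j|<|16|$. Let $F/K$ be finite and let $z_0\in F$. We record two consequences of the square criterion of section 2.

\begin{itemize}
\item[(a)] If $|\eta|<|2(A_j(z_0)-c_j)|$, then $B_j(z_0)\in F^{*2}$.

\item[(b)] If $|z_0|^2>|\pi_j/4|$, then $A_j(z_0)\in F^{*2}$. If $|z_0|^2<|4\pi_j|$, then $A_j(z_0)\in-\pi F^{*2}$. In both cases $|A_j(z_0)|\geq|\pi_j|$, so $B_j(z_0)\in F^{*2}$ by (a).
\end{itemize}

\begin{lem}\label{residues}
The polynomials $A_j$ and $B_j$ are irreducible and pairwise distinct. A root $b_0$ of $A_j$ generates $K_0$, and $\partial_{b_0}\alpha=d$. A root $b_1$ of $B_j$ generates $K_1$, and $\partial_{b_1}\alpha=u$. For a suitable choice of $b_0$ we have $|b_1-b_0|<|2b_0|$. Finally,
$$
\alpha=\sum_j(\beta_j+\gamma_j).
$$
\end{lem}

\begin{proof}
Clearly $K(b_0)=K_0$. By (a) for $i=j$ and by (b) for $i\neq j$, every $B_i(b_0)$ is a square in $K_0$. Hence $\partial_{b_0}\alpha=dB(b_0)=d$ modulo squares.

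We have $A_j(b_1)=c_j\pm\eta\sqrt d$. So $\sqrt d\in K(b_1)$, and $|A_j(b_1)|=|c|<|4\pi_j|$. It follows that $b_1^2/\pi_j=1+A_j(b_1)/\pi_j$ is a square in $K(\sqrt d)$. Therefore $K(b_1)=K_1$ and $B_j$ is irreducible. The roots of $A_j$ and $B_j$ have absolute value $|\pi_j|^{1/2}$, so the polynomials are pairwise distinct. The inequality
$$
|(b_1-b_0)(b_1+b_0)|=|A_j(b_1)|<|2b_0|^2
$$
gives $|b_1-b_0|<|2b_0|$ for one of the two roots $b_0$.

We now compute modulo squares in $K_1$. Since $|\eta|<|4c|$, we have $A_j(b_1)\equiv c_j\equiv(-1)^ju$. By (b), $A_i(b_1)\equiv 1$ for $i>j$, and $A_i(b_1)\equiv-\pi\equiv-1$ for each of the $j$ indices $i<j$. Hence $\partial_{b_1}\alpha=A(b_1)\equiv u$.

The two sides of the last formula have the same residues on ${\mathbb A}^1_K$, so they differ by a constant class. The $A_j$ and $B_j$ are monic of even degree, so both sides are unramified at $\infty$ and vanish there.
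\end{proof}

The next lemma describes the evaluation maps of $\beta_j$ and $\gamma_j$ over all finite extensions.

\begin{lem}\label{eval}
Let $F/K$ be finite, and let $z_0\in F$ with $A(z_0)B(z_0)\neq0$. At most one of the $2n$ classes $\beta_j(z_0),\gamma_j(z_0)\in\Br(F)$ is non-zero. All of them vanish if $\alpha(z_0)=0$, and also if $z_0$ lies in none of the ${\cal R}_j$.
\end{lem}

\begin{proof}
If $z_0\notin{\cal R}_j$, then $\beta_j(z_0)=\gamma_j(z_0)=0$ by (b) and the choice of $\pi$. The annuli are disjoint, so it remains to show that $\beta_j(z_0)$ and $\gamma_j(z_0)$ cannot both be non-zero.

Suppose that $\gamma_j(z_0)\neq0$. By (a),
$$
|A_j(z_0)-c_j|\leq|\eta/2|<|4c_j| .
$$
Hence $A_j(z_0)\in c_jF^{*2}$, and $\beta_j(z_0)$ is the restriction of $(d,c_j)\in\Br(K)[2]$ to $F$. Moreover $|A_j(z_0)|<|4\pi_j|$, so $\pi_j$ is a square in $F$. Thus $[F:K]$ is even and $\beta_j(z_0)=0$.

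The assertion about $\alpha(z_0)$ now follows from the last formula of Lemma \ref{residues}.
\end{proof}

\begin{prop}\label{chow}
Let $\rho:X\to\P^1_K$ be a conic bundle with class $\alpha$. Then $\deg:\CH_0(X)\to\Z$ is an isomorphism.
\end{prop}

\begin{proof}
Since $\alpha(\infty)=0$, there is a point $x_\infty\in X(K)$ above $\infty$. The group $\CH_0(X)$ is generated by the closed points of any dense open subset. So it suffices to show that $x$ is rationally equivalent to $\deg(x)\,x_\infty$ when $x$ is a closed point on a smooth fibre lying over a point of ${\mathbb A}^1_K$ where $AB\neq0$.

Let $F$ be the residue field of $x$, and let $z_0=\rho(x)\in F$. Then $\alpha(z_0)=0$ in $\Br(F)$. By Lemma \ref{eval} all the classes $\beta_j(z_0)$ and $\gamma_j(z_0)$ vanish. Put $g=N_{F/K}(z-z_0)\in K[z]$, so that
$$
{\rm div}(g)=\rho_*\big(x-\deg(x)\,x_\infty\big).
$$

We check that $(g)\cup\alpha\in H^3(K(z),\Z/2)$ has trivial residues on ${\mathbb A}^1_K$.
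\begin{itemize}
\item At $z_0$ the residue is the corestriction of $\alpha(z_0)$ from $F$ to $K(z_0)$, which is zero.
\item At a root $b_0$ of $A_j$ the residue is $(g(b_0),d)$. Its corestriction to $K$ is $(N_{F/K}A_j(z_0),d)={\rm cores}_{F/K}\,\beta_j(z_0)=0$.
\item At a root $b_1$ of $B_j$ the residue is $(g(b_1),u)$. Its corestriction to $K$ is $(N_{F/K}B_j(z_0),u)={\rm cores}_{F/K}\,\gamma_j(z_0)=0$.
\end{itemize}
Corestriction is injective on Brauer groups of local fields, so all the residues vanish. As $H^3(K,\Z/2)=0$, we get $(g)\cup\alpha=0$.

By \cite[\S 12]{MS}, an element whose cup product with the class of a quaternion algebra vanishes is a reduced norm of that algebra. Hence $g=N_{E/K(z)}(h)$, where $E/K(z)$ is a quadratic extension splitting $\alpha$ and $h\in E^*$. Let $Y$ be the smooth projective curve with function field $E$. An $E$-point of the generic fibre of $\rho$ extends to a morphism $\iota:Y\to X$ over $\P^1_K$. The cycle
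$$
x-\deg(x)\,x_\infty-\iota_*{\rm div}(h)
$$
has trivial push-forward to $\P^1_K$. It is therefore a sum of zero-cycles of degree $0$ on closed fibres.

Each of these is rationally equivalent to zero. For a smooth conic this follows from Riemann--Roch. For a singular reduced conic, passing to the normalisation shows that $\CH_0$ is generated by the singular point.
\end{proof}

\begin{prop}\label{classes}
Let $\rho:X\to\P^1_K$ be a conic bundle with class $\alpha$. The function
$$
\nu(x)=\#\{j:\ |\rho(x)|^2<|\pi_j|\}
$$
induces a surjection $X(K)/R\to\{0,1,\dots,n\}$.
\end{prop}

\begin{proof}
By Lemma \ref{residues}, Corollary \ref{Rinv} applies with $a=\pi_j$ for each $j$. Hence $\nu$ is constant on $R$-equivalence classes. We have $\nu(x_\infty)=0$.

For $0\leq j<n$ put $z_j=\pi^{jN+e+1}$. Then $v(z_j^2)=v(\pi_j)+2e+1$, and if $j<n-1$ this also equals $v(\pi_{j+1})-2e-1$. So $z_j$ lies in none of the annuli, and $\alpha(z_j)=0$ by Lemmas \ref{residues} and \ref{eval}. Thus the fibre over $z_j$ has a $K$-point, and $\nu$ takes the value $j+1$ there.
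\end{proof}

\begin{proof}[Proof of Theorem B]
The polynomials $A$ and $B$ have degrees $2n$ and $4n$, and $AB$ is separable. Hence the equation
$$
x_0^2-A(z)\,x_1^2-dB(z)\,x_2^2=0
$$
defines a conic bundle over $\P^1_K$ with class $\alpha$. It has a smooth fibre at $\infty$ and $6n$ singular geometric fibres. Now apply Propositions \ref{chow} and \ref{classes}.
\end{proof}

\begin{proof}[Proof of Proposition C]
The surface is the one above for $K=\Q_2$, $n=1$ and
$$
u=-3,\qquad d=-1,\qquad\pi=-2,\qquad c=-48,\qquad\eta=2^8 .
$$
So $\CH_0(X)\cong\Z$, and there are at least two classes.

For $z\in\Q_2$ the value $B(z)$ is a square by (a), and hence $\alpha(z)=(z^2+2,-1)$. The element $z^2+2$ is a square if $v(z)\leq-1$, and twice a square if $v(z)\geq2$. For $v(z)=0$ and $v(z)=1$ it is respectively $w$ and $2w$ with $w\equiv3\bmod 8$, and then $\alpha(z)\neq0$. Thus $X(\Q_2)$ lies over the two discs
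$$
D_1=\{v(z)\leq-1\}\cup\{\infty\},\qquad D_2=\{v(z)\geq2\}.
$$

For $\kappa=1,2$ let $Y_\kappa$ be the smooth projective conic $z^2+2=\kappa s^2$. Every rational point of $D_\kappa$ lifts to $Y_\kappa(\Q_2)$, and in particular $Y_\kappa\cong\P^1$. The pull-back of $\alpha$ to $Y_\kappa$ is $(\kappa,-B)$. This is clearly zero for $\kappa=1$. For $\kappa=2$ it equals $(2,B)$. This class vanishes already over $\Q_2(z)$, since $2$ is a square in $K_1=\Q_2(\sqrt{-1},\sqrt{-2})$ and the value at $\infty$ is zero.

Hence $Y_\kappa\to\P^1$ lifts to $X$. The fibres of $X$ over rational points of $D_\kappa$ are projective lines, so all the points of $X(\Q_2)$ over $D_\kappa$ are $R$-equivalent.
\end{proof}

\section{Applications to del Pezzo surfaces}

We keep the notation of the previous section and take $n=1$. Thus $A=z^2-\pi$, and $B$ is an even polynomial of degree $4$. Theorem A follows from Propositions \ref{chow} and \ref{classes} together with the next result.

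\begin{prop}\label{dp}
There is a del Pezzo surface of degree $2$ over $K$ which is a conic bundle with class $\alpha$.
\end{prop}

\begin{proof}
Put $s=2\pi$ and $q=z^2-ds^2$. At a root of $q$ the polynomial $A$ takes the value $ds^2-\pi\in K$, whose absolute value is $|\pi|$. As in (a), the value of $B$ there is $m^2$ for some $m\in K^*$. Put $l=mz/s$. Then $dB-l^2$ vanishes at the roots of $q$, so
$$
r=(dB-l^2)/q
$$
is an even polynomial of degree $2$. Let $X\subset\P^1\times\P^2$ be the surface of bidegree $(2,2)$ given by
\begin{equation}\label{eqdp}
A\,x_2^2-q\,x_0^2+2l\,x_0x_1+r\,x_1^2=0 .
\end{equation}
The determinant of this quadratic form is $-dAB$, which is separable of degree $6$. Hence $X$ is smooth, and the first projection is a conic bundle.

After multiplication by $-q$, equation (\ref{eqdp}) becomes
$$
(qx_0-lx_1)^2-dB\,x_1^2-qA\,x_2^2=0 .
$$
So the class of $X$ is $\alpha+(dB,q)$. At a root of $q$ we have $dB=dm^2$, which is a square in the residue field $K(\sqrt d)$. At a root $b_1$ of $B$ the value $q(b_1)$ is a square, because $|ds^2|<|4b_1^2|$. Therefore $(dB,q)$ is constant. Its value at $\infty$ is $(d,1)=0$. Thus $X$ has class $\alpha$.

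By adjunction the anticanonical bundle of $X$ is the pull-back of $\O_{\P^2}(1)$, and $K_X^2=2$. It remains to show that $X\to\P^2$ is finite. Suppose that (\ref{eqdp}) holds identically in $z$ at a geometric point $(x_0:x_1:x_2)$. The coefficient of $z$ gives $x_0x_1=0$. If $x_1=0$, then $A$ and $q$ are proportional, which is false. If $x_0=0$, then $A$ and $r$ are proportional. In that case $dB(b_0)=l(b_0)^2$ for a root $b_0$ of $A$. This is impossible, since $B(b_0)$ is a non-zero square in $K_0$ and $d$ is not a square in $K_0$.
\end{proof}

We also obtain the following consequence for descent; the deduction is that of \cite[Lemma 4.1]{STZ}.

\begin{cor}
Let $X$ be one of the surfaces of Theorems A and B. There is a universal torsor ${\cal T}\to X$ such that ${\cal T}(K)\to X(K)$ is surjective. It is not retract rational over $K$.
\end{cor}

\begin{proof}
Let $\cal T$ be the universal torsor whose fibre at $x_\infty$ is trivial. Evaluation of a torsor under a torus factors through $\CH_0(X)$ by \cite[Prop. 12]{CTS77}. So Proposition \ref{chow} shows that every point of $X(K)$ lifts to $\cal T$. Choose a smooth projective compactification ${\cal T}^c$ to which the map to $X$ extends. Then ${\cal T}^c(K)/R$ surjects onto $X(K)/R$. The former set would be a single point if $\cal T$ were retract rational.
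\end{proof}

\begin{remark}
1) The assumptions of Theorem \ref{wall} are preserved by extensions of $K$ of odd degree. Hence the classes separated by $\nu$ remain distinct over every such extension.

2) On a del Pezzo surface of degree at least $4$ the map $X(K)/R\to\CH_0(X)$ is injective, by \cite{TZ} in degree $4$ and because the surface is rational in higher degree as soon as it has a point. Our construction needs six singular fibres, and it gives no information about cubic surfaces.
\end{remark}

\end{document}
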